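# Highly connected orientations of digraphs and graphs from linear connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $180k$-strong digraph contains a spanning $k$-strong oriented subdigraph. This settles the qualitative form of a 1989 conjecture of Jackson and Thomassen, for which no finite bound was known even when $k=2$. We also prove that every $18k$-connected graph has a $k$-strong orientation, and that every $10kt$-connected graph has $t$ edge-disjoint $k$-connected spanning subgraphs. The best previous bounds for these two statements were quadratic in $k$. All three bounds are optimal up to a constant factor.

## 1. Introduction

Graphs and digraphs are finite, with no loops and no parallel edges or arcs. A digraph may contain two opposite arcs, and it is *oriented* if it does not. It is *$k$-strong* if it has more than $k$ vertices and remains strongly connected after the deletion of any set of fewer than $k$ vertices.

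Jackson and Thomassen [13] conjectured that every $2k$-strong digraph has a spanning $k$-strong oriented subdigraph. Let $\vec f(k)$ be the least integer, if there is one, that can replace $2k$ in this statement. Let $f(k)$ be the least integer such that every $f(k)$-connected graph has a $k$-strong orientation. Then $2k\le f(k)\le \vec f(k)$.

### Previous results

**Digraphs.** We have $\vec f(1)=2$ by Boesch and Tindell [3]. The finiteness of $\vec f(k)$ is a separate conjecture, recorded in [2, 15, 16] as open already for $k=2$. Positive results were known for special classes, including locally semicomplete digraphs [8], extended semicomplete digraphs [16], split digraphs [15] and dense digraphs [2].

**Graphs.** Thomassen [14] proved $f(2)=4$. Garamvölgyi, Jordán, Király and Villányi [7] proved $f(k)\le 320k^2$. The best bounds are due to Bai, Bang-Jensen and Yan [1]: $f(k)\le (25k^2+41k-16)/2$ for $k\ge3$, and $f(k)\le(8+o(1))k^2$.

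**Packing.** Improving on [7], it is shown in [1] that every $\sum_i k_i(k_i+1)$-connected graph has edge-disjoint spanning subgraphs $G_i$ with $G_i$ being $k_i$-connected. In particular, connectivity $k^2+k+2$ suffices in Kriesell's problem of deleting the edges of a spanning tree while keeping the graph $k$-connected. The proofs in [1, 7] pack rigid subgraphs, for which quadratic connectivity is necessary.

### New results

**Theorem 1.** *For every $k\ge1$, every $180k$-strong digraph contains a spanning $k$-strong oriented subdigraph.*

**Theorem 2.** *Let $k_1,\dots,k_t,\ell_1,\dots,\ell_{t'}$ be positive integers, where $t+t'\ge1$, and put*
$$K=10\sum_i k_i+18\sum_j\ell_j .$$
*Every $K$-connected graph has pairwise edge-disjoint spanning subgraphs $G_1,\dots,G_t,H_1,\dots,H_{t'}$ such that each $G_i$ is $k_i$-connected and each $H_j$ has an $\ell_j$-strong orientation.*

Thus
$$2k\le f(k)\le 18k,\qquad 2k\le\vec f(k)\le180k,$$
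and connectivity $10k+10$ suffices in Kriesell's problem. The bound on $f(k)$ improves [1] for every $k\ge3$. Complete graphs show that both theorems are optimal up to the constants. We do not obtain the conjectured exact value $2k$.

### Method

Our argument resembles the scheme that Hasanvand [9, Theorems 3.1, 6.1 and 6.2] uses for supermodular connectivity requirements. One exchanges edges for as long as this helps. When no series of exchanges helps, supermodularity organises the obstructions into a partition that no unused edge crosses. Counting edges then contradicts the connectivity of the host graph.

In [9] the exchanges take place in matroids, which are not available for $k$-strong subdigraphs. Lemma 3 below is an exchange argument for arbitrary covering constraints. It produces a family of tight constraints that is crossed by no more edges than its linear rank. For vertex cuts, a cross-free family then takes the place of the partition.

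The proof of Lemma 3 uses a lexicographic potential in the manner of Haxell [10]. Related local improvement arguments appear in [6, 11]. Uncrossing of pairs of sets comes from Frank and Jordán [5], and cross-free spanning families of pairs from Cheriyan and Vempala [4]. The count in Section 5.4 is modelled on Jain's [12]. All proofs are self-contained.

## 2. An exchange lemma

Let $E$ be a nonempty finite set, partitioned into *classes*. We are given finitely many *constraints*. Each constraint $P$ has a set $\delta(P)\subseteq E$, with indicator vector $\chi_P\in\mathbb R^E$, and an integer demand $p(P)$. We say that $P$ *contains* $e$ if $e\in\delta(P)$. A set $F\subseteq E$ is a *cover* if $F\cap\delta(P)\ne\emptyset$ whenever $p(P)>0$.

A weighting $w:E\to(0,\infty]$ is *feasible* if $w(\delta(P))\ge p(P)$ for all $P$. A constraint is *tight* if equality holds. For feasible $w$, define:

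- $\rho(w)$, the dimension of the span of $\{\chi_P: P\text{ tight}\}$;
- $u(w)$, the number of classes that meet $\delta(P)$ for some tight $P$.

**Lemma 3.** *Suppose that $E$ is a cover, and that $\rho(w)<u(w)$ for every feasible $w$ with $\rho(w)>0$. Then some cover has exactly one element in each class.*

*Proof.* Call a cover *optimal* if it meets every class and has minimum size subject to this. Suppose that optimal covers have more elements than there are classes. Fix $0<\varepsilon<1/|E|$.

For a feasible $w$ and an element $e$ with $w(e)=\infty$, put
$$\theta(w,e)=\max\{p(P)-w(\delta(P)\setminus\{e\}) : e\in\delta(P)\}\in\mathbb R\cup\{-\infty\},$$
where $\max\emptyset=-\infty$. Let $\nu(w,e)$ be the number of constraints attaining the maximum.

If $\theta(w,e)\ge\varepsilon$, lowering $w(e)$ to $\theta(w,e)$ preserves feasibility. It creates exactly $\nu(w,e)\ge1$ new tight constraints, and these are precisely the tight constraints containing $e$. If $\theta(w,e)<\varepsilon$, lowering $w(e)$ to $\varepsilon$ leaves every constraint containing $e$ strictly satisfied.

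Consider an optimal cover $F$ and elements $e_0,\dots,e_j\in F$ from distinct classes, with $j\ge0$. Let $w_{-1}$ be $\infty$ on $F$ and $\varepsilon$ elsewhere. This weighting is feasible, and its tight constraints contain no elements. Recursively put
$$\theta_h=\theta(w_{h-1},e_h),\qquad \nu_h=\nu(w_{h-1},e_h).$$
If $\theta_h\ge\varepsilon$, obtain $w_h$ from $w_{h-1}$ by lowering the weight of $e_h$ to $\theta_h$. Call $(F;e_0,\dots,e_j)$ a *state* if:

1. the class of $e_0$ contains another element of $F$;
2. $\theta_h\ge\varepsilon$ for all $h<j$;
3. for $1\le h\le j$, the class of $e_h$ meets $\delta(P)$ for some $P$ that is tight for $w_{h-1}$.

States exist, with $j=0$, and there are finitely many. Choose one whose *signature*
$$(\theta_0,\nu_0,\dots,\theta_j,\nu_j,+\infty)$$
is lexicographically least.

**Case 1: $\theta_j\ge\varepsilon$.** For each $0\le h\le j$, choose a constraint $P_h$ that contains $e_h$ and is tight for $w_h$. It contains none of $e_{h+1},\dots,e_j$, since these have infinite $w_h$-weight. So $P_0,\dots,P_j$ are tight for $w_j$, and their vectors are linearly independent.

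By hypothesis $u(w_j)>\rho(w_j)\ge j+1$. Hence some class counted by $u(w_j)$ contains none of $e_0,\dots,e_j$. Appending an element of $F$ from this class gives a state with smaller signature, a contradiction.

**Case 2: $\theta_j<\varepsilon$.** Let $w^*$ be obtained from $w_{j-1}$ by lowering the weight of $e_j$ to $\varepsilon$. It is feasible, and the elements outside $F-e_j$ have total $w^*$-weight less than $1$. So $F-e_j$ is a cover. By condition 1 and optimality, $j\ge1$.

By condition 3, some $g$ in the class of $e_j$ lies in a constraint tight for $w_{j-1}$. Its $w_{j-1}$-weight is finite and it is not among $e_0,\dots,e_{j-1}$, so $g\notin F$. Thus $F'=F-e_j+g$ is an optimal cover. Let $i$ be least such that $g$ lies in a constraint tight for $w_i$. Then $0\le i<j$.

For $-1\le h\le i$, obtain $w'_h$ from $w_h$ by giving $e_j$ weight $\varepsilon$ and $g$ weight $\infty$. Since $w'_h\ge w^*$, this weighting is feasible and no constraint containing $e_j$ is tight for it. Therefore the tight constraints of $w'_h$ are exactly the tight constraints of $w_h$ that do not contain $g$.

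The weighting $w'_{-1}$ is the initial weighting of $F'$, and $w'_h$ arises from $w'_{h-1}$ by lowering $e_h$ to $\theta_h$. For $0\le h<i$, the weightings $w_h$ and $w'_h$ have the same tight constraints. Hence
$$\theta(w'_{h-1},e_h)=\theta_h,\qquad \nu(w'_{h-1},e_h)=\nu_h .$$
By the choice of $i$, one of the $\nu_i$ constraints that became tight at stage $i$ contains $g$. So fewer than $\nu_i$ constraints containing $e_i$ are tight for $w'_i$. It follows that either $\theta(w'_{i-1},e_i)<\theta_i$, or equality holds and $\nu(w'_{i-1},e_i)<\nu_i$. Thus $(F';e_0,\dots,e_i)$ is a state with smaller signature, a contradiction. ∎

## 3. Pairs and uncrossing

Let $V$ be the vertex set and $n=|V|$. A *pair* is an ordered pair $P=(X_P,Y_P)$ of disjoint nonempty subsets of $V$, called its *sides*. Its *separator* is $S_P=V\setminus(X_P\cup Y_P)$, and $s_P=|S_P|$.

An arc *covers* $P$ if it goes from $Y_P$ to $X_P$. An undirected edge covers $P$ if it joins the two sides. Let $\delta(P)$ be the set of arcs, or edges, covering $P$. For $n>k$, a digraph is $k$-strong exactly when every pair with $s_P<k$ is covered. The same holds for $k$-connected graphs. We shall therefore apply Lemma 3 with
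$$p(P)=k-s_P .$$

Write $P\le Q$ if $X_P\subseteq X_Q$ and $Y_P\supseteq Y_Q$. The function $\psi(P)=|X_P|-|Y_P|$ is strictly increasing in this order. Two pairs *cross* if they are incomparable, $X_P\cap X_Q\ne\emptyset$, and $Y_P\cap Y_Q\neq\emptyset$. A family is *cross-free* if no two members cross.

**Lemma 4.** *Let $w$ be a feasible weighting of the arcs of a digraph, or of the edges of a graph, for the demands $k-s_P$. There is a cross-free family $\mathcal L$ of tight pairs, all with $s_P<k$, whose vectors span the vectors of all tight pairs. For a graph, $\mathcal L$ can be chosen closed under the reversal $(X,Y)\mapsto(Y,X)$.*

*Proof.* For crossing tight pairs $P,Q$, put
$$P\wedge Q=(X_P\cap X_Q,\,Y_P\cup Y_Q),\qquad P\vee Q=(X_P\cup X_Q,\,Y_P\cap Y_Q).$$
Then $s_{P\wedge Q}+s_{P\vee Q}=s_P+s_Q$, and coordinatewise
$$\chi_{P\wedge Q}+\chi_{P\vee Q}\le\chi_P+\chi_Q .$$
Feasibility forces both new pairs to be tight. Since all weights are positive, the vector inequality is an equality. Moreover, $\psi(P\wedge Q)+\psi(P\vee Q)=\psi(P)+\psi(Q)$ and $\psi(P\wedge Q)<\min\{\psi(P),\psi(Q)\}$. Hence
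$$\psi(P\wedge Q)^2+\psi(P\vee Q)^2>\psi(P)^2+\psi(Q)^2 .$$

We may assume that tight pairs exist. Let $z$ lie in the convex hull of their vectors. Among the probability distributions $\lambda$ on tight pairs with $\sum\lambda_P\chi_P=z$, choose one maximising $\sum\lambda_P\psi(P)^2$. The support of every maximiser is cross-free, since otherwise we could move mass from $P,Q$ to $P\wedge Q,P\vee Q$. For a graph, the average of $\lambda$ and its reversal is also a maximiser, so we may take the support to be closed under reversal.

The convex hull is thus covered by the spans of finitely many such families. A convex set covered by finitely many subspaces lies in one of them. Take the corresponding family and discard its members with $s_P=k$, whose vectors are zero. ∎

We use two more elementary facts.

**Cuts.** If $D$ is $K$-strong and $|S|<K$, then $D-S$ is $(K-|S|)$-strong, and hence $(K-|S|)$-arc-strong. So for every nonempty proper subset $R$ of $V\setminus S$,
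$$\text{at least } K-|S| \text{ arcs of } D-S \text{ enter } R,\text{ and at least } K-|S| \text{ leave } R. \tag{1}$$
The analogous statement holds for the edges of a $K$-connected graph.

**Forests.** A *forest* is a finite poset in which the elements above any given element form a chain. Its *leaves* are its minimal elements. Cut every element that has at least two children away from its children. This splits a forest with $m\ge1$ leaves into at most $2m-1$ *branches*. A branch is a chain $P_1,\dots,P_q$ in which $P_i$ is the only child of $P_{i+1}$. An element outside a branch that lies below one of its members lies below all of them.

## 4. Graphs: proof of Theorem 2

**Lemma 5.** *Let $G$ be $K$-connected, with $K\ge3k$. Let $\mathcal L$ be a nonempty cross-free family of pairs with $s_P<k$, and let $u$ be the number of edges covering at least one member. Then*
$$|\mathcal L|<\frac{16kK}{(K-k)^2}\,u .$$

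*Proof.* Since $n>K$, averaging gives a vertex $v_0$ that lies outside the separators of at least $(1-k/K)|\mathcal L|$ members. After reversing all pairs if necessary, the family $\mathcal L'=\{P\in\mathcal L:v_0\in Y_P\}$ satisfies
$$|\mathcal L'|\ge\frac{K-k}{2K}|\mathcal L| .\tag{2}$$
Two members of $\mathcal L'$ are comparable or have disjoint sets $X_P$. So $(\mathcal L',\le)$ is a forest. Let $m$ be its number of leaves.

In each branch $P_1,\dots,P_q$, consider the indices $i=1,1+2k,1+4k,\dots$ with $i+2k\le q$. For each, put $C=P_i$, $T=P_{i+2k}$ and $R=X_T\cap Y_C$. Then
$$2k\le\psi(T)-\psi(C)=|X_T\setminus X_C|+|Y_C\setminus Y_T|\le2|R|+s_C+s_T,$$
so $R\ne\emptyset$. If $b$ is the total number of these sets $R$, then
$$|\mathcal L'|\le 2k(2m-1+b).$$

Since $R\subseteq X_T\setminus X_C$, these $b$ sets and the $m$ sets $X_P$ of the leaves are pairwise disjoint. By (1), each leaf is covered by at least $K-k$ edges.

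Each $R$ is a proper subset of $V\setminus(S_C\cup S_T)$, because it misses $v_0$. So at least $K-2k$ edges leave it in $G-(S_C\cup S_T)$. Each of them has its other end in $X_C$ or in $Y_T$, and so covers $C$ or $T$. Therefore
$$2u\ge m(K-k)+b(K-2k)\ge(2m+b)(K-k)/2 .$$
This gives $|\mathcal L'|<8ku/(K-k)$, and (2) finishes the proof. ∎

*Proof of Theorem 2.* Use one *colour* for each required subgraph. The class of an edge $e$ consists of one copy of $e$ for each colour $G_i$, and one copy of each orientation of $e$ for each colour $H_j$.

For every colour and every pair $P$, introduce a constraint containing the elements of that colour that cover $P$. Its demand is $k_i-s_P$ or $\ell_j-s_P$, respectively. The set of all elements is a cover. A cover with one element in each class gives the required subgraphs and orientations.

Let $w$ be feasible with $\rho(w)>0$, and put $u=u(w)>0$. Apply Lemma 4 to each colour. Each resulting family is covered by at most $u$ edges of the graph.

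For colour $H_j$ we have $\ell_j\le K/18$. By Lemma 5, its tight vectors have rank at most
$$16\left(\tfrac{18}{17}\right)^2\frac{\ell_j}{K}\,u<\frac{18\ell_j}{K}\,u .$$
For colour $G_i$ we have $k_i\le K/10$. Its family is closed under reversal, and a pair and its reversal have the same vector. So its rank is at most
$$8\left(\tfrac{10}{9}\right)^2\frac{k_i}{K}\,u<\frac{10k_i}{K}\,u .$$
Summing over the colours gives $\rho(w)<u$. Lemma 3 applies. ∎

## 5. Digraphs: proof of Theorem 1

The argument of Lemma 5 does not extend to digraphs, because the arcs entering and leaving the region between two comparable pairs need not cover either pair. The following lemma also uses the weights.

**Lemma 6.** *Let $D$ be $K$-strong, with $K=180k$, and let $w$ be feasible for the demands $k-s_P$. Let $\mathcal L$ be a nonempty cross-free family of tight pairs with linearly independent vectors. Let $U$ be the simple graph on $V$ in which $xy$ is an edge if some arc between $x$ and $y$ covers a member of $\mathcal L$. Then $|\mathcal L|<|E(U)|$.*

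*Proof of Theorem 1 from Lemma 6.* Apply Lemma 3 to the arcs of $D$, where a class consists of the one or two arcs joining two given vertices. Let $w$ be feasible with $\rho(w)>0$. Choose a basis $\mathcal L$ within the family given by Lemma 4. Then
$$\rho(w)=|\mathcal L|<|E(U)|\le u(w).$$
So some cover has one arc in each class. It is a spanning $k$-strong oriented subdigraph. ∎

The rest of this section proves Lemma 6. Every member of $\mathcal L$ has a nonzero vector, so $s_P<k$. For $Z\subseteq V$ write
$$d(Z)=\sum_{v\in Z}\deg_U(v).$$
Most members will be paid for by two edge-ends of $U$ each. The remaining members will be paid for by vertex sets that each carry at least $K-2k$ unused edge-ends.

### 5.1 Central, small and large members

Call a member $P$ *central* if $|\psi(P)|<k$. Both its sides then have more than $n/2-k\ge n/3$ vertices.

Two members with the same value of $\psi$ are incomparable, so they have disjoint $X$-sides or disjoint $Y$-sides. Among six central members with the same value, Ramsey's theorem would give three with pairwise disjoint $X$-sides or three with pairwise disjoint $Y$-sides. This is impossible. Hence
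$$\text{there are at most }10k\text{ central members.}\tag{3}$$

For a non-central member $P$, let $I_P$ be its smaller side, called *inner*, and let $J_P$ be its larger side. Then $|J_P|>n/2$. Say that $P$ has *type* $+$ if $I_P=X_P$, and type $-$ otherwise. Put $\varphi(P)=|I_P|-|J_P|$.

**Claim 1.** *Let $P,Q$ be distinct non-central members with $I_P\cap I_Q\neq\emptyset$ and $\varphi(P)\le\varphi(Q)$.*

*(a) If they have the same type, then $I_P\subseteq I_Q$, $J_P\supseteq J_Q$ and $\varphi(P)<\varphi(Q)$.*

*(b) If $\varphi(Q)-\varphi(P)\ge2k-1$, then $I_P\cap J_Q=\emptyset$ and $I_Q\cap J_P\ne\emptyset$.*

*(c) In all cases, $|I_P\setminus I_Q|<k$.*

*Proof.* The sets $J_P$ and $J_Q$ meet. If the types agree, cross-freeness makes $P$ and $Q$ comparable, which gives (a).

If the types differ, then $X_P\cap Y_Q$ and $Y_P\cap X_Q$ are both nonempty, so $P$ and $Q$ are incomparable. Hence their $X$-sides or their $Y$-sides are disjoint. Whatever the types, therefore, at least one of $I_P\cap J_Q$ and $I_Q\cap J_P$ is empty.

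If the first is empty, then $I_P\setminus I_Q\subseteq S_Q$. If the second is empty, then
$$0\le|I_P\setminus I_Q|\le n-|I_Q|-|J_P|=\tfrac12\bigl(s_P+s_Q+\varphi(P)-\varphi(Q)\bigr)\le k-1,$$
and in particular $\varphi(Q)-\varphi(P)\le2k-2$. This proves (b) and (c). ∎

Call a non-central member *small* if $|I_P|<2k$, and *large* otherwise. Choose a largest collection of small members with pairwise disjoint inner sides. Let $m_0$ be its size and $W$ the union of its inner sides. Then $|W|\le2km_0$.

By Claim 1(a), the small members of one type are ordered by nesting, and at most $m_0$ of them are minimal. Those at or above a given minimal one have distinct values of $n+\varphi(P)=2|I_P|+s_P<5k$. Thus
$$\text{there are at most }10km_0\text{ small members.}\tag{4}$$

List the large members in nondecreasing order of $\varphi$. Write $P\prec Q$ if $P$ is listed before $Q$ and $I_P\cap I_Q\neq\emptyset$.

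Suppose that $P\prec Q\prec Q'$, or that $P\prec Q$ and $P\prec Q'$. Then Claim 1(c) and $|I_P|\ge2k$ give $I_P\cap I_Q\cap I_{Q'}\ne\emptyset$. Hence $\prec$ is a partial order and defines a forest. From now on, order terms refer to $\prec$. Incomparable members have disjoint inner sides. Let $m$ be the number of leaves.

By Claim 1(a), a chain takes each value of $\varphi$ at most twice. So Claim 1(b) gives the following.
$$\text{If }Q\text{ is at least }4k-1\text{ levels above }P,\text{ then } I_P\cap J_Q=\emptyset \text{ and } I_Q\cap J_P\neq\emptyset .\tag{5}$$

### 5.2 Windows and stretches

Make the following definitions in each branch $P_1\prec\dots\prec P_q$ of this forest.

**Windows.** An index $i<q$ is a *switch* if $P_i$ and $P_{i+1}$ have different types. Scan the switches $i\le q-8k$ in increasing order. *Select* the first one, and then each one that exceeds the previously selected switch by at least $8k$.

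For a selected $i$, let $T=P_{i+4k}$, and let $C$ be the one of $P_i,P_{i+1}$ whose type is opposite to that of $T$. The set $I_T\cap J_C$ is a *window*, with *bottom* $C$ and *top* $T$. It is nonempty by (5). Let $b$ be the number of windows in all branches.

**Stretches.** A *run* is a maximal interval $P_\alpha,\dots,P_\beta$ of members of the same type. If $\beta-\alpha>8k$, call
$$P_{\alpha+4k},\dots,P_{\beta-4k}$$
a *stretch*. Its *bottom* is $C=P_{\alpha+4k}$, its *top* is $T=P_{\beta-4k}$, and its *core* is $A=I_T\cap J_C$. Its members other than $C$ are its *steps*.

**Claim 2.** *At most $16k(2m+b)$ large members are not steps. There are at most $2m+b$ stretches.*

*Proof.* If $P_x$ is not a step, then $x\le4k+1$, or $x>q-4k$, or $x\in[i-4k+1,\,i+4k+1]$ for some switch $i$. Every switch either exceeds $q-8k$ or lies in $[i',i'+8k-1]$ for a selected switch $i'$. So $x$ lies in
$$[1,4k+1]\ \cup\ [q-12k+2,\,q]\ \cup\bigcup_{i'\text{ selected}}[i'-4k+1,\,i'+12k].$$
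This accounts for at most $16k$ indices per branch and $16k$ per window.

A run containing a stretch starts either at the beginning of its branch or just after a switch $i\le q-8k$. Two such switches differ by more than $8k$, so each interval $[i',i'+8k-1]$ contains at most one. ∎

**Claim 3.** *The cores are pairwise disjoint, and so are the windows. No core meets a window or the inner side of a leaf.*

*Proof.* Let $A$ be a core with bottom $C$ and top $T$, and let $Q$ be a large member.

- If $Q$ is incomparable with $T$, then $A\cap I_Q=\emptyset$.
- If $Q\preceq C$, then $Q$ lies in the run of $C$ or at least $4k$ levels below $C$. By Claim 1(a) or (5), $I_Q\cap J_C=\emptyset$. So $A\cap I_Q=\emptyset$.
- If $Q\succeq T$, then in the same way $I_T\cap J_Q=\emptyset$. So $A\cap J_Q=\emptyset$.

Every leaf falls under one of the first two cases.

Now take another core or a window, with bottom $C'$ and top $T'$. Then $T'$ is incomparable with $T$, or $T'\preceq C$, or $C'\succeq T$. This is clear for different branches and for two stretches in one branch. For a window in the same branch as $A$, it holds because its switch satisfies $i<\alpha$ or $i\ge\beta$, where $P_\alpha,\dots,P_\beta$ is the run of $C$. In each case $A$ misses $I_{T'}\cap J_{C'}$.

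For two windows, either their tops are incomparable, or the bottom of one is at least $4k$ levels above the top of the other. For windows in different branches this uses the condition $i\le q-8k$. They are disjoint in both cases, by (5) in the second. ∎

### 5.3 Unused edge-ends

Put $\mu=\max\{m_0,m,b\}$. Let $Z$ be the union of the sets $A\setminus W$ over all cores $A$.

**Claim 4.** $d(V\setminus Z)\ge(K-2k)\mu$.

*Proof.* By (1), every non-central member $P$ has $d(I_P)\ge K-k$.

Let $R=I_T\cap J_C$ be a window. It is a nonempty proper subset of $V\setminus(S_C\cup S_T)$, since $I_C\setminus S_T\ne\emptyset$. Every other vertex of that set lies in $J_T$ or in $I_C$.

If $T$ has type $+$ and $C$ has type $-$, then every arc entering $R$ in $D-(S_C\cup S_T)$ covers $T$ or $C$. If the types are reversed, the same holds for every arc leaving $R$. So $d(R)\ge K-2k$ by (1).

Now consider the $m_0$ inner sides forming $W$, the $m$ inner sides of the leaves, and the $b$ windows. Each of these three collections consists of pairwise disjoint subsets of $V\setminus Z$, by Claim 3 and the definition of $Z$. Use the largest collection. ∎

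### 5.4 Counting steps

**Claim 5.** *A stretch with core $A$ has at most $\frac12d(A\setminus W)+4k+4|A\cap W|$ steps.*

*Proof.* Let $C$ and $T$ be the bottom and top. The members of the stretch have one type and are nested. As we go up the stretch, a vertex can therefore *move* only in the direction $J\to S\to I$, possibly skipping $S$.

Call an arc *active* if it covers a member of the stretch. Its *inner end* is its head if the type is $+$, and its tail if the type is $-$. The other end is its *outer end*. It covers a member $P$ exactly when its inner end is in $I_P$ and its outer end is in $J_P$. No vertex moves from $I$ to $J$, so two opposite arcs cannot both be active. Thus distinct active arcs give distinct edges of $U$.

Let $P$ belong to the stretch and let $v\notin S_P$. Both sides of $P$ have at least two vertices, so moving $v$ into the separator gives a pair whose demand is smaller by one. Since $P$ is tight and $w$ is feasible,
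$$\text{the arcs of }\delta(P)\text{ incident with }v\text{ have total weight at most }1.\tag{6}$$
In particular, active arcs have weight at most $1$. Call an active arc *heavy* if its weight is $1$, and *light* otherwise.

All active arcs with inner end $v$ cover the first member of the stretch with $v\in I_P$. All active arcs with outer end $v$ cover the last member with $v\in J_P$. By (6), each vertex is the inner end of at most one heavy arc and the outer end of at most one heavy arc.

An active arc that does not have both ends in $A$ has its inner end in $I_C\cup S_C$ or its outer end in $J_T\cup S_T$. If its inner end is in $I_C$, it covers $C$. If its outer end is in $J_T$, it covers $T$. So the number of heavy arcs that do not have both ends in $A$ is at most
$$(k-s_C)+s_C+(k-s_T)+s_T=2k.$$
Let $z$ be the number of heavy arcs with both ends in $A\setminus W$. Then there are at most $z+2k+2|A\cap W|$ heavy arcs in all.

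For a step $P$, let $P^-$ be its child and put $\Delta_P=\delta(P)\,\triangle\,\delta(P^-)$. We count three kinds of steps.

*(i) Steps for which $\Delta_P$ has no light arc.* Their vectors $\chi_P-\chi_{P^-}$ are linearly independent and supported on the heavy arcs. So there are at most $z+2k+2|A\cap W|$ such steps.

*(ii) Steps at which a vertex of $S_C\cup S_T\cup(A\cap W)$ moves between $P^-$ and $P$.* Within the stretch, a vertex of $S_C\cup S_T$ moves at most once, and any vertex moves at most twice. So there are at most $2k+2|A\cap W|$ such steps.

*(iii) All other steps.* Let there be $y$ of them. For such a step, $\Delta_P$ contains a light arc. The difference $w(\delta(P))-w(\delta(P^-))$ is an integer, and light weights lie strictly between $0$ and $1$. So $\Delta_P$ contains at least two light arcs.

For each light arc in $\Delta_P$, charge one end of the corresponding edge of $U$, as follows.

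- If the arc covers $P$ but not $P^-$, charge its inner end. This lies in $I_P\setminus I_{P^-}\subseteq A\cup S_C$.
- If the arc covers $P^-$ but not $P$, charge its outer end. This lies in $J_{P^-}\setminus J_P\subseteq A\cup S_T$.

The charged vertex moves at this step. The step is not of kind (ii), so that vertex lies in $A\setminus W$. No edge-end is charged twice, because a vertex enters $I$ at most once and leaves $J$ at most once.

The $z$ heavy arcs inside $A\setminus W$ supply $2z$ further edge-ends. Hence $d(A\setminus W)\ge2y+2z$. Adding the bounds for the three kinds of steps proves the claim. ∎

### 5.5 Proof of Lemma 6

If $\mu=0$, all members are central. Then (3) and (1) give $|\mathcal L|\le10k<K-k\le|E(U)|$.

Suppose that $\mu\ge1$. The cores are disjoint and $|W|\le2km_0$. So (3), (4) and Claims 2 and 5 give
$$
\begin{aligned}
|\mathcal L|&\le10k+10km_0+16k(2m+b)+\tfrac12d(Z)+4k(2m+b)+8km_0\\
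&\le\tfrac12d(Z)+88k\mu .
\end{aligned}
$$
By Claim 4 and $K=180k$,
$$\tfrac12d(Z)=|E(U)|-\tfrac12d(V\setminus Z)\le|E(U)|-89k\mu .$$
Therefore $|\mathcal L|\le|E(U)|-k\mu<|E(U)|$. This proves Lemma 6, and with it Theorem 1. ∎
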